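\documentclass[11pt]{article}
\usepackage[a4paper,margin=.8in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,esint,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\LP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\bF}{\mathbf F}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\bb}[1]{\llbracket #1\rrbracket}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=1pt}

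\title{Global Well-Posedness for the Three-Dimensional Stochastic Tamed
Navier--Stokes Equations with Space--Time White Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Navier--Stokes equations on the three-dimensional torus, with
viscosity $\nu$ and cubic taming $\beta|u|^2u$, are globally well posed under
forcing by space--time white noise whenever $4\nu\beta>1$. One linear counterterm
is needed. The solution is probabilistically strong and pathwise unique, for noise
of any intensity and data of any size in a Besov space of negative regularity.
At positive times it obeys bounds that do not depend on the initial datum, and it
has an invariant measure. The main estimate is uniform in the volume, and it also
gives a stationary, spatially homogeneous solution on $\R^3$.
\end{abstract}

\noindent\textbf{Keywords:} singular stochastic PDEs; tamed Navier--Stokes
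equations; space--time white noise; global solution.\\
\textbf{MSC 2020:} 60H17, 60H15, 35Q30, 76D05.

\tableofcontents

\section{Introduction}

Sufficiently strong cubic damping makes the three-dimensional Navier--Stokes
equations (NSE) globally well posed. This survives random forcing, provided that
the forcing is regular enough for an energy estimate. Podder and Kumar \cite{PK}
recently allowed initial velocities of infinite energy, with noise taking values in
$H^1$. We ask whether taming still prevents blow-up when the forcing itself supplies
infinite energy, at all times and on all small scales. The basic example of such a
forcing is space--time white noise.

The equation under study is
\begin{equation}\label{eq:main}
\dd u=\bigl[\nu\Delta u-\LP\diver(u\otimes u)-\beta\LP(|u|^2u)+\alpha u\bigr]\dd t
+\sigma\LP\dd W,\qquad \diver u=0,
\end{equation}
where $\LP$ is the Leray projection, $\alpha,\sigma\in\R$, and $W$ is a cylindrical
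Wiener process on $L^2$. The term $\beta|u|^2u-\alpha u$ is the form that the taming
term of R\"ockner and Zhang takes at large velocities.

The linear part of \eqref{eq:main} has solutions of regularity just below $-\frac12$,
so neither nonlinear term is classically defined. Even after renormalization the
usual routes to a global bound are closed. The velocity has no local energy. The
pressure rules out the maximum principle, and testing with $|u|^{p-2}u$ gives no
sign. Moreover, convection scales exactly like the damping and is not a term of
lower order.

\subsection{Related literature}

R\"ockner and Zhang \cite{RZ} established global well-posedness and ergodic
properties of the stochastic tamed NSE with $H^1$-valued noise. Brze\'zniak and
Dhariwal \cite{BD} studied the equation on $\R^3$, and Agresti and Veraar \cite{AV}
included it in their critical variational theory. Kinra and Mohan \cite{KM} treated
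the Brinkman--Forchheimer equations with finite-energy data and noise. Podder and
Kumar \cite{PK} reached arbitrary data in $L^3(\R^3)$ with Wiener and jump noise.
In all these works the velocity is a function. Without noise, Hajduk and Robinson
\cite{HR} proved global regularity for $4\nu\beta\ge1$.

For the untamed NSE with space--time white noise, global results in two dimensions
are due to Da Prato and Debussche \cite{DD} and to Hairer and Rosati \cite{HaRo}.
In three dimensions, Zhu and Zhu \cite{ZZ} proved local well-posedness. Hofmanov\'a,
Zhu and Zhu \cite{HZZ} constructed global solutions by convex integration, and
these solutions are not unique.

Without convection and pressure, \eqref{eq:main} is the dynamical $\Phi^4_3$ model.
Mourrat and Weber \cite{MW} showed that this model comes down from infinity; see
also \cite{GH,MoW}. These proofs use $L^p$ testing or the maximum principle.
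Chevyrev and Gubinelli \cite{CG} derived such bounds for a large class of local
equations from a coercivity property in $L^\infty$, and they list the extension to
nonlocal equations as an open problem.

\subsection{The singular global problem and its scope}

We solve the global problem for \eqref{eq:main} on the torus under the condition
$4\nu\beta>1$. This range includes the cubic tamings in \cite{RZ} and \cite{PK}.
To our knowledge it is the first global well-posedness theorem for a
three-dimensional incompressible flow with Navier--Stokes convection and ordinary
viscosity that is driven by space--time white noise.

The noise here is additive and Gaussian, and the data lie in $B^{-\eta}_{\infty,\infty}$
with $\eta<\frac23$. The result therefore does not contain that of \cite{PK}.
On $\R^3$ we prove existence of a stationary solution but not uniqueness.
Uniqueness of the invariant measure is not addressed.

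\subsection{Main results and proof strategy}

Theorem~\ref{thm:torus} concerns the torus and Theorem~\ref{thm:space} the whole
space. The proof has three parts.

First, we split the Stokes kernel, Leray projection included, into pieces of compact
support. This makes the small-scale analysis local in spite of the pressure.
Finite-range decompositions are familiar in field theory \cite{BGM}, and
pressure-free local representations of the velocity appear in \cite{OL}. We then use
the effective force of Kupiainen \cite{Ku} and Duch \cite{Du}, truncated with a
remainder as in \cite{DGR}. The pieces of our kernel jump in time, so we estimate
the effective force by the Gaussian Poincar\'e inequality instead of cumulants.
This idea comes from \cite{LOTT}.

Second, we assign to each space--time point the length $\ell$ below which the
solution is perturbative. Solution-dependent scales are used in \cite{MoW,CG}, and
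a regularity scale in \cite{CN}. Smoothing $u$ slightly below the variable scale
$\ell$ produces a solenoidal field $U$. It solves the \emph{deterministic} tamed NSE
with a force whose squared $L^2$ norm is a small multiple of $\int\ell^{-6}$.
Conversely, $\int\ell^{-6}$ is controlled by $\int(|U|^6+|\partial_tU|^2)$.

Third, the $H^1$ estimate and the Calder\'on--Zygmund theory of the $\frac43$-Laplacian
bound the last integral by the squared norm of the force. The small multiple is then
absorbed. Since $6$ exceeds the parabolic dimension $5$, a bound on $\int\ell^{-6}$
bounds $\ell$ from below.

\subsection{Organization of the paper}

Section~\ref{sec:setting} fixes the setting and states the theorems.
Section~\ref{sec:force} contains the stochastic estimates and
Section~\ref{sec:local} the local theory. The field $U$ is constructed in
Section~\ref{sec:scale}, and the global bound is proved in Section~\ref{sec:global}.
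Section~\ref{sec:long} treats invariant measures and the whole space.

\section{Functional setting, hypotheses, and main results}\label{sec:setting}

\subsection{Spatial setting and notation}

Let $\T=(\R/L\mathbb Z)^3$ with $L\ge1$. Functions on $\T$ are identified with
periodic functions on $\R^3$. Fix
\[
\tfrac12<\eta<\tfrac23,\qquad \tfrac38\le s<\tfrac12,\qquad
0<\kappa<\min\{\tfrac1{20},\eta-\tfrac12\},\qquad \delta=\tfrac12-\kappa .
\]
Let $(\Delta_q)_{q\ge0}$ be Littlewood--Paley blocks, and let
$\|w\|_{-\eta}=\sup_q2^{-\eta q}\|\Delta_qw\|_\infty$ be the norm of $\mathcal C^{-\eta}$.
The state space $E$ is the closure in $\mathcal C^{-\eta}$ of the smooth solenoidal
fields. For paths we use
\[
\|u\|_{\mathbb X_T}=\sup_{t\le T}\|u(t)\|_{-\eta}
+\sup_q\ \sup_{t/2\le t'<t\le T}2^{-\eta q}(t\wedge4^{-q})^s\,
\frac{\|\Delta_q(u(t)-u(t'))\|_\infty}{(t-t')^s}.
\]

For $z=(t,x)$ put $|z|=\max\{|t|^{1/2},|x|\}$. Balls in this metric are written
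$B(z,h)$, and $Q(z,h)=B(z,h)\cap\{t'\le t\}$. With a large integer $r$, to be fixed in
Section~\ref{sec:force}, define the seminorms at scale $2^{-j}$
\[
\|\varphi\|_{j,z}=\|\varphi(t+4^{-j}\cdot,x+2^{-j}\cdot)\|_{C^s([-1,0];C^r(B_1))},
\qquad [g]_{j,z}=\|g(t,x+2^{-j}\cdot)\|_{H^{-r}(B_1)},
\]
where $B_1$ is the unit ball of $\R^3$. We write $\|\varphi\|^*_{j,z}$ for the
supremum of $\|\varphi\|_{j,\cdot}$ over $Q(z,C2^{-j})$, and $[g]^*_{j,z}$ for the
quadratic mean of $[g]_{j,\cdot}$ over the same set. The constant $C$ in a star is
purely geometric. It is allowed to increase finitely many times.

\subsection{Probabilistic setting and hypotheses}

Let $\xi=\partial_tW$ be an $\R^3$-valued white noise on $\R\times\T$.

\paragraph{Taming hypothesis (T).} We assume $\nu>0$ and $4\nu\beta>1$.

\paragraph{Regularization (N).} Let $\varrho\in C_c^\infty(\R^3)$ be radial with
integral one, and let $\varrho_\eps=\eps^{-3}\varrho(\cdot/\eps)$. For
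$\eps\in(0,1]$ consider
\begin{equation}\label{eq:reg}
\dd u_\eps=\bigl[\nu\Delta u_\eps+\LP\cN(u_\eps)+(\alpha+c_\eps)u_\eps\bigr]\dd t
+\sigma\LP\dd(\varrho_\eps*W),\qquad \cN(u)=-\diver(u\otimes u)-\beta|u|^2u .
\end{equation}
For smooth solenoidal data, \eqref{eq:reg} has a global solution that is smooth in
$x$ and H\"older continuous in $t$ with every exponent below $\frac12$. This is
classical and is recalled after Lemma~\ref{lem:energy}. We shall see that the
solution map extends continuously to $E$.

The substitution $u(t,x)=\nu\tilde u(\nu t,x)$ replaces $(\nu,\beta)$ by
$(1,\nu\beta)$ and rescales $\alpha$, $c_\eps$ and $\sigma$. From now on $\nu=1$,
$\beta>\frac14$ and $\cL=\partial_t+1-\Delta$.

\subsection{A finite-range decomposition of the Stokes kernel}

Let $\chi(t,x)$ be smooth, radial in $x$, equal to one near the origin and supported
in $\{|z|<\frac12\}$. Let $\chi_0\in C_c^\infty(\{|x|<\frac12\})$ be radial with
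integral one. For $j\ge0$ define three operators:
\begin{itemize}[itemsep=1pt]
\item $K_j$ is convolution with $\chi(4^jt,2^jx)$ times the fundamental solution of $\cL$;
\item $S_j$ is convolution in $x$ with $8^j\chi_0(2^jx)$;
\item $N_j$ is convolution in $x$ with $(1-S_j)(4\pi|x|)^{-1}$, so that $-\Delta N_j=1-S_j$.
\end{itemize}
Set
\begin{gather*}
H_j=1-\cL K_j,\qquad J_j=1-(1-H_j)(1-S_j),\qquad \Gamma_j=K_j\curl\curl N_j,\\
T_j=K_jN_j-K_{j+1}N_{j+1},\qquad G_j=\curl\curl T_j=\Gamma_j-\Gamma_{j+1}.
\end{gather*}

\begin{lemma}[Local representation]\label{lem:kernel}
All these kernels are supported in $\{t\ge0,\ |z|\le2^{-j}\}$, and $J_j1=1$.
\begin{enumerate}
\item If $\cL u+\nabla p=f$ and $\diver u=0$, then $u-J_ju=\Gamma_jf$ and
$J_{j+1}u-J_ju=G_jf$.
\item For $t>0$, $a\in\{0,1\}$ and $b\ge0$, the kernel of $T_j$ satisfies
$|\partial_t^a\nabla^bT_j|\lesssim2^{j(1+2a+b)}$.
\item Each of $J_j$ and $4^j\cL T_j$ is the sum of a convolution in $x$ and a convolution
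in $(t,x)$. The kernels are smooth, with uniform bounds after rescaling by $2^{-j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Newton's theorem on radial potentials, the kernel of $N_j$ vanishes for
$|x|\ge2^{-j-1}$. Its $L^1$ norm is $O(4^{-j})$. The kernels of $H_j$, $K_j-K_{j+1}$
and $N_j-N_{j+1}$ are smooth at scale $2^{-j}$. Since $\Gamma_j$ annihilates
gradients and $\curl\curl u=-\Delta u$, we have
$\Gamma_jf=\cL K_j(1-S_j)u=u-J_ju$. This is (i).

For (ii) write $T_j=(K_j-K_{j+1})N_j+K_{j+1}(N_j-N_{j+1})$. In the second term all
spatial derivatives can be put on $N_j-N_{j+1}$, and
$\partial_tK_{j+1}=(\Delta-1)K_{j+1}-H_{j+1}$ for $t>0$. Finally,
$\cL T_j=(N_j-N_{j+1})-H_jN_j+H_{j+1}N_{j+1}$, which gives (iii).
\end{proof}

\subsection{The effective force}

A \emph{force} is a pair $F=(A,B)$ of a vector field and a tensor field. Its
components are also written $F^A$ and $F^B$. It represents $F^\sharp=A+\diver B$,
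and the operators above always act on $F^\sharp$. A vector field $g$ is regarded as
the force $(g,0)$. We let $[F]_{j,z}$ denote $[F^\sharp]_{j,z}$ with $r+1$ in place of
$r$, so that $[F]_{j,z}\lesssim[A]_{j,z}+2^j[B]_{j,z}$. We also put
\[
\bb F_{j,z}=\sum_{b=0}^22^{(2-b)j}\|\nabla^bT_jF\|_{j,z},
\]
and a star on this seminorm denotes the supremum over $Q(z,C2^{-j})$.

Let $M$ be a real, radial, rapidly decreasing Fourier multiplier in $x$. Equation
\eqref{eq:reg} corresponds to $M_\eps=\sigma\hat\varrho(\eps\,\cdot)$. Define
\[
F[\varphi]=\bigl(M\xi+(c^{(2)}+c^{(4)})\varphi-\beta|\varphi|^2\varphi,\ -\varphi\otimes\varphi\bigr).
\]
We give $M\xi$, $c^{(2)}$ and $c^{(4)}$ the noise degrees $1$, $2$ and $4$. A term of
noise degree $n$ and degree $m$ in $\varphi$ has \emph{order} $n+m$. The effective
force is the formal series $F_j=\sum F_j^{n,m}$ that solves
\begin{equation}\label{eq:eff}
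F_j[\varphi]=F[\varphi+\Gamma_jF_j[\varphi]].
\end{equation}
This equation determines the series by recursion on the order. Each
$F_j^{n,m}=(A_j^{n,m},B_j^{n,m})$ is a symmetric $m$-linear map, whose arguments
are taken smooth in $x$. Its value at $z$ depends only on $M\xi$ and $\varphi$ in
$Q(z,C2^{-j})$.

The only term of order one is $(M\xi,0)$. With $X_j=\Gamma_jM\xi$, the lowest other
terms are
\begin{equation}\label{eq:low}
\begin{aligned}
&-(\varphi+X_j)\otimes(\varphi+X_j)&&\text{in $B$, of order two},\\
&c^{(2)}(\varphi+X_j)-\beta|\varphi+X_j|^2(\varphi+X_j)&&\text{in $A$, of order three}.
\end{aligned}
\end{equation}
For fixed $M$ and $(n,m)\ne(1,0)$, the field $F_j^{n,m}[\varphi]$ is continuous in $t$
and smooth in $x$. As $j\to\infty$ it converges locally uniformly, with its spatial
derivatives, to the corresponding term of $F[\varphi]$. Uniqueness in \eqref{eq:eff}
gives
\begin{equation}\label{eq:semi}
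F_i[\varphi]=F_j[\varphi+(\Gamma_i-\Gamma_j)F_i[\varphi]],\qquad i\le j .
\end{equation}

The law of $M\xi$ is invariant under translations and under signed permutations of
the coordinates. Hence, on constant vectors $e$, the map $e\mapsto\E A_0^{n,1}[e]$ is a
multiple of the identity. We choose $c^{(2)}$ and then $c^{(4)}$ so that
\begin{equation}\label{eq:ren}
\E A_0^{2,1}[e]=0,\qquad \E A_0^{4,1}[e]=(1+\alpha)e .
\end{equation}
For $M=M_\eps$ we set $c_\eps=c^{(2)}+c^{(4)}-1-\alpha$. Then \eqref{eq:reg} reads
$\cL u+\nabla p=F[u]^\sharp$. Note that $c^{(2)}=\frac53\beta\,\E|X_0|^2$, and that
$c_\eps=0$ if $\sigma=0$.

Let $\bF_j=\sum_{n+m\le11}F_j^{n,m}$ be the truncated effective force.
Proposition~\ref{prop:noise} shows that it has a limit as $\eps\to0$, which we label by
$\eps=0$. Because its range is finite, it is also defined for white noise on
$\R\times\R^3$.

\subsection{Renormalized solutions and main results}

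\begin{definition}[Renormalized solutions]\label{def:sol}
Let $\eps\in[0,1]$ and let $I$ be an interval. For a solenoidal distribution $u$ on
$I\times\T$ or $I\times\R^3$, put
\[
u_j=J_ju,\qquad e_j=u_{j+1}-u_j-G_j\bF_j[u_j].
\]
We call $u$ a \emph{solution} if, locally uniformly in $z$ as $j\to\infty$,
\[
\|u_j\|_{j,z}=O(2^{\eta j}),\qquad \|e_j\|_{j,z}=O(4^{-j}),
\]
and if $\cL u+\nabla p=\lim_j\bF_j[u_j]^\sharp$ in distributions for some $p$ on the
same domain. A solution on $(0,T]\times\T$ \emph{has datum $u_0$} if, in addition,
$u\in C([0,T];E)$, $u(0)=u_0$ and $\|u\|_{\mathbb X_T}<\infty$.
\end{definition}

For $\eps>0$ the classical solutions of \eqref{eq:reg} are solutions in this sense.
Indeed, $e_j=G_j(F[u]-\bF_j[u_j])$, and $(F[u]-\bF_j[u_j])^\sharp$ tends to zero locally
uniformly.

\begin{theorem}[Global well-posedness on the torus]\label{thm:torus}
Assume \textup{(T)} and \textup{(N)}, and let $c_\eps$ be as above. There is a random
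continuous map $[0,\infty)\times E\ni(t,u_0)\mapsto\Phi_t(u_0)\in E$, independent of
$\varrho$, with the following properties.
\begin{enumerate}
\item For all $T,R,p<\infty$, the solution $u_\eps$ of \eqref{eq:reg} with datum $u_0$
satisfies
\[
\lim_{\eps\to0}\E\sup_{\|u_0\|_{-\eta}\le R}\ \sup_{t\le T}
\|u_\eps(t)-\Phi_t(u_0)\|_{-\eta}^p=0 .
\]
\item The process $\Phi_t(u_0)$ is adapted to $W$. Almost surely, for all $u_0\in E$ and
$T<\infty$, it is the only solution on $(0,T]$ with $\eps=0$ and datum $u_0$. The map
$u_0\mapsto\Phi_\cdot(u_0)\in C([0,T];E)$ is Lipschitz on bounded sets.
\item The solution comes down from infinity: for all $p<\infty$ and $t>0$,
\[
\E\sup_{u_0\in E}\|\Phi_t(u_0)\|_{-\eta}^p\le C_p(1\wedge t)^{-3p}.
\]
\item $\Phi$ defines a Feller Markov process on $E$ that has an invariant probability
measure.
\end{enumerate}
\end{theorem}

\begin{theorem}[A stationary solution on the whole space]\label{thm:space}
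Assume \textup{(T)}. On some probability space there are a white noise $\xi$ on
$\R\times\R^3$ and a process $u\in C(\R;\mathcal C^{-\eta}_{\rm loc}(\R^3))$ that is a
solution on $\R\times\R^3$ with $\eps=0$. The law of $(u,\xi)$ is invariant under all
space--time translations. For each $t$, the noise after time $t$ is independent of
$(u,\xi)$ before time $t$.
\end{theorem}

\section{Estimates for the effective force}\label{sec:force}

We begin with the elementary properties of the seminorms.

\begin{lemma}[Change of scale]\label{lem:calc}
Let $i\ge j$ and $z=(t,x)$.
\begin{enumerate}
\item $[g]_{j,z}^2\lesssim8^j\int_{|y-x|\le2^{1-j}}[g]_{i,(t,y)}^2\dd y$ and
$[\varphi g]_{j,z}\lesssim\|\varphi\|_{j,z}[g]_{j,z}$.
\item $\|\varphi\|_{i,z}\lesssim\|\varphi\|_{j,z}$ and
$\|\varphi-\varphi(z)\|^*_{i,z}\lesssim4^{-s(i-j)}\|\varphi\|^*_{j,z}$.
\item $\|G_jF\|_{j,z}\lesssim\bb F_{j,z}\lesssim4^{-j}[F]^*_{j,z}$. In the second
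inequality, the left side may be computed with $s=\frac12$ and any number of spatial
derivatives.
\item $\|J_jG_iF\|_{j,z}\lesssim2^{j-i}\sup_{Q(z,C2^{-j})}\bb F_{i,\cdot}$.
\item Let $w=w_0+\sum_{i\ge i_0}G_iF_i$, where $|w_0|\le a$ and
$\bb{F_i}_{i,(t,x)}\le a2^{\eta i}$ for all $x$. Then $\|w(t)\|_{-\eta}\lesssim a$. If this
holds for all $t\le T$, and also $\|w_0\|_{0,z}\le a$, then $\|w\|_{\mathbb X_T}\lesssim a$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), split the test function by a continuous partition of unity at scale $2^{-i}$
and use the Cauchy--Schwarz inequality. Part (ii) follows by scaling. For (iii),
Lemma~\ref{lem:kernel}(ii) shows that the rescaled operator $4^jT_j$ maps
$L^2_tH_x^{-r-1}$ locally into $H^1_tC_x^b\subset C_t^{1/2}C_x^b$ for every $b$.

For (iv), move $\curl\curl$ onto $J_j$. This gains $4^{j-i}$, while passing to the time
H\"older norm at scale $2^{-j}$ costs $4^{s(i-j)}\le2^{i-j}$. The same argument bounds
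$\Delta_qG_iF_i$ for $i\ge q$, and the bounds are summable because $\eta<1$. For $i<q$
we use $\|G_iF_i\|_{i,\cdot}\lesssim a2^{\eta i}$ directly. This proves (v).
\end{proof}

For an $m$-linear map $V$, let $|V|_{j,z}$ be the supremum of
$[V[\varphi_1,\dots,\varphi_m]]_{j,z}$ over all arguments with
$\sup_{z'}\|\varphi_l\|_{j,z'}\le1$. For $m=0$ this is $[V]_{j,z}$. We read
$\bb{F_j^{n,m}}_{j,z}$ as an operator norm in the same way, and $|V|^*_{j,z}$ is a
quadratic mean. If $V$ is a component of $F_j^{n,m}$, cutting off the arguments gives
\begin{equation}\label{eq:locality}
[V[\varphi_1,\dots,\varphi_m]]_{j,z}\lesssim|V|_{j,z}\prod_l\|\varphi_l\|^*_{j,z}.
\end{equation}

Assign the homogeneity $\rho_A=n\delta+m-3$ to $A_j^{n,m}$, and $\rho_B=\rho_A+1$ to
$B_j^{n,m}$. We write $Y_j=\cO(2^{-j\rho})$ if
$\|Y_j\|_{L^p(\Omega)}\lesssim_{p,\theta}2^{-j(\rho-\theta)}$ for all $p<\infty$ and
$\theta>0$. Such bounds multiply. They are also preserved by a maximum over
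$O(2^{Cj})$ variables that satisfy them uniformly.

Let $\partial_h$ be the derivative with respect to $\xi$ in a direction $h$. Below, $h$
ranges over the unit ball of $L^2(\R\times\T)$. For polynomials $Y$ of the noise we have
the Gaussian Poincar\'e inequality
\begin{equation}\label{eq:poincare}
\|Y-\E Y\|_{L^p(\Omega)}\lesssim_p\bigl\|\sup_h|\partial_hY|\bigr\|_{L^p(\Omega)},
\qquad 2\le p<\infty .
\end{equation}
Let $\|\cdot\|_{(3/2)}$ be the norm of $L^2(\T)$ at a fixed time, and $\|\cdot\|_{(5/2)}$
the norm of $L^2(I\times\T)$ for a unit interval $I$.

\begin{proposition}[Bounds on the coefficients]\label{prop:coef}
Suppose that $|M(k)|\le C_M(1+|k|)^\kappa$ and that $r$ is large. Let $n+m\le11$, let
$F_j=F_j^{n,m}$, and let $V_j$ be one of its components, with homogeneity $\rho$. With
constants that depend on $M$ only through $C_M$,
\begin{align}
\sup_x|V_j|_{j,(t,x)}&=\cO(2^{-j\rho})&&(m\ge1),\label{eq:I}\\
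\sup_x\bb{F_j}^*_{j,(t,x)}&=\cO(2^{-j(\rho_A+2)}),\label{eq:II}\\
\sup_h\bigl\||\partial_hV_j|_{j,\cdot}\bigr\|_{(\gamma)}&=\cO(2^{-j(\rho+\gamma)})
&&(\gamma=\tfrac52,\text{ or }\gamma=\tfrac32\text{ and }m\ge1),\label{eq:III}\\
\sup_h\bigl\|\bb{\partial_hF_j}^*_{j,\cdot}\bigr\|_{(\gamma)}&=\cO(2^{-j(\rho_A+2+\gamma)})
&&(\gamma=\tfrac32,\tfrac52).\label{eq:IV}
\end{align}
For $n=0$ the coefficients are deterministic, and \eqref{eq:I} holds without the loss
$\theta$.
\end{proposition}

\begin{proof}
We use induction on $(n+m,n)$ in lexicographic order. The index $r$ will be increased
finitely many times, which preserves the bounds already obtained.

By Lemma~\ref{lem:calc}(iii), \eqref{eq:I} implies \eqref{eq:II} when $m\ge1$. Likewise
\eqref{eq:III} with $\gamma=\frac52$ implies \eqref{eq:IV} for both values of $\gamma$.
Here we use that a mean over a time window of length $4^{-j}$ is at most $4^j$ times
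the full time integral. It remains to prove \eqref{eq:III}, \eqref{eq:II} for $m=0$,
and \eqref{eq:I}.

\emph{Step 1: increments.} Let $n+m\ge2$. By \eqref{eq:semi}, $D_j=V_j-V_{j+1}$ is a
finite sum of components of terms
\[
F_{j+1}^{n_0,m_0}[\psi_1,\dots,\psi_{m_0}].
\]
Each $\psi_l$ is either an argument $\varphi$ or an inner factor
$G_jF_j^{n_l,m_l}[\varphi,\dots]$, and there is at least one inner factor. All factors
precede $(n,m)$ in the induction. Indeed, the inner factors have smaller order, and the
outer factor has order $n+m$ only if all inner factors are $G_jM\xi$, in which case
$n_0<n$.

An inner factor has homogeneity $n_l\delta+m_l-1$, so the homogeneities add up to
$\rho$. Therefore \eqref{eq:locality} and the induction hypothesis give, for all
$m\ge0$ and both values of $\gamma$,
\begin{equation}\label{eq:incr}
\sup_x|D_j|_{j,(t,x)}=\cO(2^{-j\rho}),\qquad
\sup_h\bigl\||\partial_hD_j|_{j,\cdot}\bigr\|_{(\gamma)}=\cO(2^{-j(\rho+\gamma)}).
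\end{equation}
For the second bound we apply the Leibniz rule. If $\partial_h$ falls on the outer
factor, which has $m_0\ge1$, we use \eqref{eq:III}. If it falls on an inner factor, we
use \eqref{eq:IV} for that factor and \eqref{eq:I} for the outer one. In the latter case
with $\gamma=\frac52$, we divide $I$ into windows of length $4^{-j}$, and we bound the
outer factor by the largest of its quadratic means over these windows.

\emph{Step 2: proof of \eqref{eq:III}.} For $(n,m)=(1,0)$ the bound reads
$\|[Mh]_{j,\cdot}\|_{(5/2)}\lesssim2^{\kappa j}$, which follows from the assumption on $M$.
For $n=0$ there is nothing to prove. In all other cases $\partial_hV_i\to0$ as
$i\to\infty$, so $\partial_hV_j=\sum_{i\ge j}\partial_hD_i$. By \eqref{eq:low}, a nonzero
component has $\rho\ge-1-2\kappa$ if $m\ge1$, and $\rho\ge-\frac32-3\kappa$ if $m=0$.
Thus $\rho+\gamma>0$, and we can sum \eqref{eq:incr} by Lemma~\ref{lem:calc}(i),(ii).

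\emph{Step 3: proof of \eqref{eq:II} for $m=0$.} Let $Y$ be a rescaled spatial
derivative of $4^jT_jF_j$ at a point, or a rescaled time increment of such a derivative
divided by the square root of the rescaled time difference. The mean of $T_jF_j$ is a
constant vector, and it vanishes by the symmetry $x\mapsto-x$. By
Lemma~\ref{lem:calc}(iii),
\[
|\partial_hY|\lesssim4^{-j}2^{5j/2}\bigl\|[\partial_hF_j]_{j,\cdot}\bigr\|_{(5/2)}.
\]
Hence $Y=\cO(2^{-j(\rho_A+2)})$ by \eqref{eq:poincare} and Step 2. Since $s<\frac12$,
Kolmogorov's criterion on each cell of size $2^{-j}$ gives \eqref{eq:II}.

\emph{Step 4: proof of \eqref{eq:I} for $\rho>0$.} Here the corresponding term of $F$
is zero, so $V_j=\sum_{i\ge j}D_i$ and we sum \eqref{eq:incr}. For $n=0$ this covers
everything except $A^{0,3}$ and $B^{0,2}$, which are explicit. No loss occurs for $n=0$,
because only factors with $n=0$ appear.

\emph{Step 5: proof of \eqref{eq:I} in the remaining cases.} These are
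\[
A^{1,2},\quad A^{2,1},\quad A^{2,2},\quad A^{3,1},\quad A^{4,1},\quad B^{1,1},\quad B^{2,1},
\]
and all have $\rho<0$. Let $\bar V_j(z)$ be the multilinear form obtained by applying
$V_j$ to constant vectors. Let $\bar V_j(\varphi)$ be its pointwise action on fields, and
define $\bar D_j$ in the same way. The terms of $F$ act pointwise, so
\[
V_j[\varphi]-\bar V_j(\varphi)=\sum_{i\ge j}\bigl(D_i[\varphi]-\bar D_i(\varphi)\bigr).
\]
Near a point $z'$, the $i$th summand equals
$(D_i[\varphi]-D_i[\varphi(z')])-(\bar D_i(\varphi)-\bar D_i(\varphi(z')))$. By
Lemma~\ref{lem:calc}(ii), its seminorm $[\cdot]_{i,z'}$ is
$\lesssim4^{-s(i-j)}|D_i|_{i,z'}$. The sum is therefore $\cO(2^{-j\rho})$ if
$\rho+2s>0$. This holds for every term in the list except $A^{2,1}$, and for $A^{2,1}$
the difference is zero by \eqref{eq:low}.

It remains to bound $\bar V_j$. Test it at time $t$ against a function
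$\psi\in H_0^r(B_1)$ rescaled around $x$. By Lemma~\ref{lem:calc}(i), the derivative
$\partial_h$ of this pairing is
$\lesssim\|\psi\|_{H^r}2^{3j/2}\||\partial_hV_j|_{j,\cdot}\|_{(3/2)}$. We apply
\eqref{eq:poincare} and Step 2, and sum over an orthonormal basis of $H_0^{r+2}(B_1)$.
The embedding of this space in $H_0^r(B_1)$ is Hilbert--Schmidt. So, with $r+2$ in place
of $r$, we get $[\bar V_j-\E\bar V_j]_{j,z}=\cO(2^{-j\rho})$. By
Lemma~\ref{lem:calc}(i), the supremum over $x$ obeys the same bound.

Finally, $\E\bar V_j$ is a constant tensor. For $A^{1,2}$, $A^{2,2}$, $B^{1,1}$ and
$B^{2,1}$ it has three indices, so it vanishes by the symmetry $x\mapsto-x$. For
$A^{3,1}$ it vanishes by the symmetry $\xi\mapsto-\xi$. For $A^{2,1}$ and $A^{4,1}$ we
use \eqref{eq:ren}, \eqref{eq:incr} and $\rho<0$ to get
\[
|\E\bar V_j|\le|\E\bar V_0|+\sum_{i<j}|\E\bar D_i|=\cO(2^{-j\rho}).\qedhere
\]
\end{proof}

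Some terms of $\bF_j[0]$ are not functions of time, so we subtract them once and for
all. Put
\[
\Theta_0=\bF_0[0],\qquad \Theta=\Theta_0-H_0\Theta_0,\qquad Z=K_0\LP\Theta_0 .
\]
Then $\cL Z=\LP\Theta$. With $\bar\rho=n(1-\eta)+m-3$, consider the quantities
\begin{equation}\label{eq:list}
\begin{gathered}
2^{j\bar\rho}|A_j^{n,m}|^*_{j,z},\quad 2^{j(\bar\rho+1)}|B_j^{n,m}|^*_{j,z}\quad(m\ge1),
\qquad 2^{j(\bar\rho+2)}\bb{F_j^{n,m}}_{j,z}\quad(m=0),\\
2^{-3\eta j}[(\bF_j[0]-\Theta)^A]^*_{j,z},\qquad
2^{-2\eta j}[(\bF_j[0]-\Theta)^B]^*_{j,z},\qquad 2^{-\eta j}\bb\Theta_{j,z},\\
\|H_0\Theta_0\|_{0,z},\qquad\|K_0S_0\Theta_0\|_{0,z},\qquad\|J_0Z\|_{0,z}.
\end{gathered}
\end{equation}
Here $j\ge0$, $n\ge1$, $n+m\le11$, and the stars are taken with $C=1$. For $M=M_\eps$,
let $b_\eps(z)$ be one plus the supremum of these quantities. Let $D_{\eps,\eps'}(z)$ be
the same supremum for the differences of the objects built from $M_\eps$ and $M_{\eps'}$.

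\begin{proposition}[Convergence of the enhanced noise]\label{prop:noise}
For all $p<\infty$, all $z$ and all $\eps,\eps'\in(0,1]$,
\[
\E\sup_{B(z,1)}b_\eps^p\le C_p,\qquad
\E\sup_{B(z,1)}D_{\eps,\eps'}^p\le C_p(\eps\vee\eps')^{\kappa p}.
\]
The second bound also holds when the two objects use different mollifiers. The first is
uniform in $L$ for large $L$.
\end{proposition}

\begin{proof}
We first prove the bound on $b$ for any $M$ as in Proposition~\ref{prop:coef}. Since
$1-\eta<\delta$, the first line of \eqref{eq:list} is $\cO(2^{-cj})$ for some $c>0$.
This leaves room for the suprema over $j$ and $z$.

For the second line, \eqref{eq:semi} expresses $F_0^{n,0}-F_j^{n,0}$ as a sum of terms
\[
F_j^{n_0,m}[\phi_j^{n_1},\dots,\phi_j^{n_m}],\qquad m\ge1,\quad n_l<n,\qquad
\phi_j^n=\sum_{i<j}G_iF_0^{n,0}.
\]
Suppose that $\|\phi_j^{n'}\|_{j,z}=\cO(2^{(1-\delta)j})$ for $n'<n$. A nonzero $A$
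component has $n_0+m\ge3$, and a nonzero $B$ component has $n_0+m\ge2$. So the two
components of the difference are $\cO(2^{3(1-\delta)j})$ and $\cO(2^{2(1-\delta)j})$.
With \eqref{eq:II} we get $\bb{F_0^{n,0}}_{j,z}=\cO(2^{(1-\delta)j})$, and summation
gives the same bound for $\phi_j^n$. This closes an induction on $n$, and we recall that
$1-\delta<\eta$.

The kernels of $H_0$ and $K_0S_0$ have the properties of $T_0$ that were used in Step 3
above. Hence $H_0\Theta_0$ and $K_0S_0\Theta_0$ have all moments in $C_t^{s'}C_x^{r'}$
locally, for all $s'<\frac12$ and all $r'$. The same then holds for
\[
J_0Z=Z-\Gamma_0\Theta=\LP K_0S_0\Theta_0+\Gamma_0H_0\Theta_0,
\]
because $\LP$ is bounded on $W^{s',p}(I;W^{r',p}(\T))$.

For $M=M_\eps$, every object except $Z$ is a finite-range function of $\xi$. Its local
law therefore does not depend on $L$ once $L$ is large. The norm of $\LP$ above is
uniform in $L$, and the fields are invariant in law under translations. So the bound on
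$J_0Z$ is uniform as well.

For the differences, put $h=(\eps\vee\eps')^\kappa$ and
$M^\tau=M_\eps+\tau(M_{\eps'}-M_\eps)$. Since $|M_{\eps'}-M_\eps|\lesssim h|k|^\kappa$, the
multipliers $M^\tau$ with $0\le\tau\le11/h$ have a common constant $C_M$. Every object
$Y(\tau)$ in \eqref{eq:list} is a polynomial of degree at most $11$ in $\tau$. Lagrange
interpolation writes $Y(1)-Y(0)$ as a combination of $Y(0),Y(1/h),\dots,Y(11/h)$ with
coefficients $O(h)$. This proves the second bound.
\end{proof}

The objects in \eqref{eq:list} thus converge as $\eps\to0$, almost surely along
$\eps=2^{-i}$, to limits that do not depend on $\varrho$. The field $\Theta_0^\sharp$
converges as a distribution, because
$\Theta_0^\sharp=H_0\Theta_0+\cL K_0S_0\Theta_0-\cL\Delta\sum_jT_j\Theta_0$. This defines
the case $\eps=0$. The bounds above and all algebraic identities remain valid in that
case. From $Z=J_0Z+\sum_iG_i\Theta$ and Lemma~\ref{lem:calc} we obtain
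\begin{equation}\label{eq:Z}
\|J_jZ\|_{j,z}\lesssim b_\eps(z)2^{\eta j},\qquad
\|Z\|_{\mathbb X_1}\lesssim\sup_{[0,1]\times\T}b_\eps ,
\end{equation}
together with the corresponding bounds for differences.

\section{Local theory}\label{sec:local}

From here until the end of Proposition~\ref{prop:apriori} the arguments are
deterministic. We fix a large geometric constant $C_0$. The next lemma is used twice:
near the initial time, and on small balls in Section~\ref{sec:scale}.

\begin{lemma}[Remainder estimate]\label{lem:rem}
Let $u$ be a solution on $(0,T]\times\T$, with $T\le1$ and $\eps\in[0,1]$. Let $d$ be a
$1$-Lipschitz function with $0\le d\le\sqrt t$. Suppose that $a\ge1$, that
$ad^{1-\eta}\le1$, that $b_\eps\le a$ on $\{d>0\}$, and that
\[
\|u_j\|_{j,z}\le a2^{\eta j}\qquad\text{whenever }k:=2^jd(z)\ge C_0 .
\]
Then $R_j=\sum_{i\ge j}(\bF_{i+1}[u_{i+1}]-\bF_i[u_i])$ converges. The force
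$g=\bF_j[u_j]+R_j-\Theta$ does not depend on $j$, and $\cL(u-Z)=\LP g$. There is a
constant $C_1$ such that, for $k\ge C_1$,
\begin{gather}
\|e_j\|_{j,z}\lesssim a2^{\eta j}k^{-2-\eta},\quad
[R_j^A]^*_{j,z}\lesssim a^32^{3\eta j}k^{-2-\eta},\quad
[R_j^B]^*_{j,z}\lesssim a^22^{2\eta j}k^{-2-\eta},\label{eq:R}\\
[g^A]^*_{j,z}\lesssim a^32^{3\eta j},\qquad[g^B]^*_{j,z}\lesssim a^22^{2\eta j}.\label{eq:g}
\end{gather}
Let $u'$ be a second solution, with parameter $\eps'$, that satisfies the same
hypotheses. Suppose that $D_{\eps,\eps'}\le\varkappa a$ on $\{d>0\}$, and that
$\|u_j-u_j'\|_{j,z}\le\varkappa a2^{\eta j}$ for $k\ge C_0$. Then \eqref{eq:R} and
\eqref{eq:g} hold for the differences, with an additional factor $\varkappa$.
\end{lemma}

\begin{proof}
Put $\mu_j=a2^{-(1-\eta)j}$, so that $\mu_j\le k^{-(1-\eta)}\le k^{-1/3}$. Choose $C'$ so
large that, for $k\ge C'$, we have $d\ge d(z)/2$ and $2^jd\ge2C_0$ on all starred
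neighbourhoods of $z$ used below.

Evaluate a coefficient of order $o$ with $m\ge1$ on arguments of size
$2^j\mu_j=a2^{\eta j}$. By \eqref{eq:locality} and \eqref{eq:list}, its components are
bounded in $[\cdot]^*_{j,z}$ by $C8^j\mu_j^o$ and $C4^j\mu_j^o$. For every $m\ge0$, its
image under $G_j$ is bounded by $C2^j\mu_j^o$. In particular
\begin{equation}\label{eq:triv}
\|e_j\|_{j,z}\lesssim a2^{\eta j}\qquad(k\ge C').
\end{equation}

By \eqref{eq:semi},
$\bF_{j+1}[\varphi+G_j\bF_j[\varphi]]=\bF_j[\varphi]+\mathcal E_j[\varphi]$, where
$\mathcal E_j$ is a finite sum of composite terms of order at least $12$. Therefore
\begin{equation}\label{eq:r}
\mathsf r_j:=\bF_{j+1}[u_{j+1}]-\bF_j[u_j]
=\bF_{j+1}[u_{j+1}]-\bF_{j+1}[u_{j+1}-e_j]+\mathcal E_j[u_j].
\end{equation}
Let $\mathfrak m$ be the supremum of $\|e_j\|_{j,z}k^{2+\eta}/(a2^{\eta j})$ over all $j,z$
with $k\ge C'$. We may assume that it is finite. Indeed, this follows from
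Definition~\ref{def:sol} if $d$ is replaced by $(d-h)_+$, and we can let $h\downarrow0$ at
the end.

The $A$ components in \eqref{eq:r} have order at least three and the $B$ components
order at least two. Also $\mu_j^9\le k^{-3}$. So, for $k\ge2C'$,
\[
[\mathsf r_j^A]^*_{j,z}\lesssim(1+\mathfrak m)8^j\mu_j^3k^{-2-\eta},\qquad
[\mathsf r_j^B]^*_{j,z}\lesssim(1+\mathfrak m)4^j\mu_j^2k^{-2-\eta}.
\]
As $j$ increases these bounds decay like $2^{(2\eta-2)j}$ and $2^{(\eta-2)j}$. By
Lemma~\ref{lem:calc}(i), the series $R_j$ converges and obeys the same bounds. The
equation in Definition~\ref{def:sol} then reads $\cL u+\nabla p=(\bF_j[u_j]+R_j)^\sharp$.
Lemma~\ref{lem:kernel}(i) gives $e_j=G_jR_j$, and hence
\[
\|e_j\|_{j,z}\le C(1+\mathfrak m)\,\mu_j\,a2^{\eta j}k^{-2-\eta}.
\]
For $k$ above a fixed constant we have $C\mu_j\le\frac12$. For smaller $k$ we use
\eqref{eq:triv}. Thus $\mathfrak m\lesssim1$, which proves \eqref{eq:R}. The bound
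\eqref{eq:g} follows from
$g=(\bF_j[0]-\Theta)+(\bF_j[u_j]-\bF_j[0])+R_j$.

For two solutions, define $\mathfrak m'$ as above with $e_j-e_j'$ in place of $e_j$. Each
term in \eqref{eq:r} is multilinear in the coefficients, in $u_j$ and $u_{j+1}$, and in
$e_j$. Its difference is a sum of terms in which exactly one factor is differenced. That
factor contributes $\varkappa$, or $\mathfrak m'$ if it is $e_j-e_j'$. The preceding
bounds therefore hold for the differences with $\varkappa+\mathfrak m'$ in place of
$1+\mathfrak m$, and \eqref{eq:triv} holds with the factor $\varkappa$. The same
absorption gives $\mathfrak m'\lesssim\varkappa$.
\end{proof}

\begin{proposition}[Short-time bound and stability]\label{prop:local}
Let $\theta=1-\frac32\eta>0$. Let $b$ bound $b_\eps$ and $b_{\eps'}$ on $[0,1]\times\T$, and
let $D$ bound $D_{\eps,\eps'}$ there. There is $c>0$ such that the following holds for
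$R\ge1$ and $T\le c(R+b)^{-2/\theta}$.
\begin{enumerate}
\item If $\eps>0$ and $u_0$ is smooth with $\|u_0\|_{-\eta}\le R$, then
$\|u_\eps\|_{\mathbb X_T}\lesssim R+b$.
\item Let $u,u'$ be solutions with parameters $\eps,\eps'\in[0,1]$ and data $u_0,u_0'$. If
their norms in $\mathbb X_T$ are at most $R$, then
$\|u-u'\|_{\mathbb X_T}\lesssim\|u_0-u_0'\|_{-\eta}+D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Splitting $u$ into Littlewood--Paley blocks gives
$\|u_j\|_{j,z}\lesssim2^{\eta j}\|u\|_{\mathbb X_T}$ for $2^j\sqrt t\ge C_0$. Put
$a=C(\|u\|_{\mathbb X_T}+b)$ and assume $a^2T^\theta\le1$. Then Lemma~\ref{lem:rem}
applies with $d=\sqrt t$. Write
\[
u=Z+e^{t(\Delta-1)}(u_0-Z(0))+y,\qquad \cL y=\LP g,\quad y(0)=0 .
\]
Fix $q$ and $t$, and let $\tau=t\wedge4^{-q}$. We use \eqref{eq:g} with $2^j$ a large
fixed multiple of $\tau^{-1/2}$ and obtain
\begin{equation}\label{eq:window}
\sup_x\Bigl(\fint_{t-\tau/2}^t|\Delta_q\LP g(t',x)|^2\dd t'\Bigr)^{1/2}
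\lesssim\frac{m_q(\tau)}\tau,\qquad
m_q(\tau)=a^3\tau^{1-3\eta/2}+a^22^q\tau^{1-\eta}.
\end{equation}
On the $q$th block, the kernel of $e^{t(\Delta-1)}$ is bounded by $e^{-c4^qt}$ times a
kernel that is independent of $t$ and has $L^1$ norm $O(1)$. In Duhamel's formula we use
dyadic time windows before $4^{-q}$ and windows of length $4^{-q}/2$ afterwards. Both
powers of $\tau$ in $m_q$ are positive, so $\|\Delta_qy(t)\|_\infty\lesssim m_q(\tau)$.

The equation for $y$ then shows that $\partial_t\Delta_qy$ also satisfies
\eqref{eq:window}. Hence
$\|\Delta_q(y(t)-y(t'))\|_\infty\lesssim m_q(\tau)((t-t')/\tau)^s$ for $t/2\le t'<t$. Since
$m_q(\tau)\lesssim a^3T^\theta2^{\eta q}$, we get $\|y\|_{\mathbb X_T}\lesssim a^3T^\theta$.
Together with \eqref{eq:Z} this gives
\[
\|u\|_{\mathbb X_T}\lesssim\|u_0\|_{-\eta}+b+(\|u\|_{\mathbb X_T}+b)^3T^\theta .
\]
In case (i) the left side is continuous in $T$ and tends to $\|u_0\|_{-\eta}$ as
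$T\downarrow0$. A continuity argument proves (i).

For (ii), take $a=C(R+b)$ and $\varkappa=C(\|u-u'\|_{\mathbb X_T}+D)/a$. The same
computation gives
\[
\|u-u'\|_{\mathbb X_T}\lesssim\|u_0-u_0'\|_{-\eta}+D+a^2T^\theta(\|u-u'\|_{\mathbb X_T}+D),
\]
and the last term is absorbed.
\end{proof}

\section{The regularity scale and the regular part of the solution}\label{sec:scale}

Let $\eps>0$, and let $u$ solve \eqref{eq:reg} with a smooth datum. We work on
$\cD=(0,1]\times\T$, and all balls are intersected with $\cD$. The parameter $\Lambda$ is
large and will be fixed in Proposition~\ref{prop:apriori}. Implicit constants in this
section do not depend on $\Lambda$, $L$, $\eps$ or $u$.

Call $h\in(0,1]$ \emph{admissible} at $z=(t,x)$ if
\[
\|u_j\|_{j,z}\le h^{\eta-1}2^{\eta j}\qquad
\text{for all $j$ with }2^j\min\{h,\sqrt t\}\ge C_0 .
\]
Any number smaller than an admissible one is admissible. Let $h_1(z)$ be the supremum of
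the admissible numbers. Since $u$ is regular, $\inf h_1>0$. Put
\begin{gather*}
h_2(z)=\min\bigl\{\tfrac12\sqrt t,\ (\Lambda^4b_\eps(z))^{-1/(1-\eta)}\bigr\},\qquad
\ell_i(z)=\inf_{z'\in\cD}\bigl(h_i(z')+|z-z'|\bigr),\\
\ell=\min\{\ell_1,\ell_2\},\qquad\lambda=1/\ell .
\end{gather*}
The function $\ell$ is positive and $1$-Lipschitz. It satisfies $\ell\le\frac12\sqrt t$,
$\ell\le\Lambda^{-8}$ and $b_\eps\le\Lambda^{-4}\lambda^{1-\eta}$. Let $\bar b(x)$ be the
supremum of $b_\eps(t',x')$ over $t'\in[0,1]$ and $|x'-x|\le1$. Then
\begin{equation}\label{eq:l2}
\ell_2(t,x)^{-1}\le C_\Lambda\bigl(t^{-1/2}+\bar b(x)^3\bigr).
\end{equation}
In particular $\int_\cD t^3\lambda^6<\infty$.

Below the scale $\ell$ the solution is better than the definition of $\ell$ requires, and
its force is close to the deterministic one. Recall that $g=F[u]-\Theta$.

\begin{lemma}[Improved bounds below the regularity scale]\label{lem:improve}
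Fix $z_0\in\cD$ and write $\ell=\ell(z_0)$, $\lambda=1/\ell$ and $k=k_j=2^j\ell$. There is
a constant $C_2$ such that the following holds for $z\in B(z_0,\ell/8)$ and $k\ge C_2$.
\begin{enumerate}
\item $\|u_j\|_{j,z}\lesssim\lambda(k^{2\eta-1}+\Lambda^{-4}k^\eta)$ and
$\bb g_{j,z}\lesssim\lambda k^\eta$.
\item If also $k\le10\Lambda$, then
\[
\|u_j\|_{j,z}\lesssim\lambda,\qquad|\nabla u_j(z)|\lesssim\lambda^2,\qquad
[g]^*_{j,z}\lesssim\lambda^3,\qquad[g-\cN(u_j)]^*_{j,z}\lesssim\lambda^3k^{-1/3},
\]
and the oscillation of $\cN(u_j)$ on $Q(z,C2^{-j})$ is $\lesssim\lambda^3k^{-3/4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The number $\ell/3$ is admissible on $B(z_0,\ell/3)$, and
$b_\eps\lesssim\Lambda^{-4}\lambda^{1-\eta}$ there. So Lemma~\ref{lem:rem} applies with
$d=(\ell/3-|z-z_0|)_+$ and $a=(\ell/3)^{\eta-1}$. On $B(z_0,\ell/4)$, for $k\ge C_2$, it
gives
\begin{equation}\label{eq:start}
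\|u_j\|_{j,z}\lesssim\lambda k^\eta,\qquad\|e_j\|_{j,z}\lesssim\lambda k^{-2},\qquad
[R_j]^*_{j,z}\lesssim\lambda^3k^{\eta-1},\qquad\bb g_{j,z}\lesssim\lambda k^{2\eta-1}.
\end{equation}
Each of the finitely many steps below shrinks the ball by $C\ell/C_2$, which is harmless
for large $C_2$.

Let $w_j=u_{j+1}-u_j=G_j\bF_j[u_j]+e_j$. Each coefficient with $n\ge1$ carries the factor
$b_\eps$, and each coefficient with $n=0$ has degree $m\ge2$. Thus
\begin{equation}\label{eq:boot}
\|w_j\|_{j,z}\lesssim\lambda\Bigl(k^{-1}\bigl(\|u_j\|^*_{j,z}/\lambda\bigr)^2+k^{-2}
+\Lambda^{-4}k^\eta\Bigr).
\end{equation}
Let $j_0$ be the first index with $k\ge C_2$. Then $\|u_{j_0}\|_{j_0,z}\lesssim\lambda$ and
$u_j=u_{j_0}+\sum_{j_0\le i<j}w_i$. Inserting \eqref{eq:start} in \eqref{eq:boot} and
summing proves (i).

Now let $k\le10\Lambda$, so that $\Lambda^{-4}k^\eta\lesssim k^{-2}$. By (i) we have
$\|u_j\|_{j,z}\lesssim\lambda k^{1/3}$. Then \eqref{eq:boot} gives
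$\|w_j\|_{j,z}\lesssim\lambda k^{-1/3}$, and so $\|u_j\|_{j,z}\lesssim\lambda$. One more use
of \eqref{eq:boot} gives $\|w_j\|_{j,z}\lesssim\lambda k^{-1}$. By
Lemma~\ref{lem:calc}(ii) and $2s\ge\frac34$,
\begin{equation}\label{eq:osc}
|\nabla u_j|\lesssim\lambda^2\log k,\qquad
\|u_j-u_j(z)\|^*_{j,z}\lesssim\lambda\sum_{j_0\le i\le j}k_i^{-1}(k_i/k)^{3/4}
\lesssim\lambda k^{-3/4}.
\end{equation}

The force $g-\cN(u_j)$ consists of four groups of terms, which we bound in
$[\cdot]^*_{j,z}$.
\begin{itemize}[itemsep=1pt]
\item The remainder $R_j$ is $\lesssim\lambda^3k^{-1/3}$ by \eqref{eq:start}.
\item The term $\bF_j[0]-\Theta$ and the terms with $n,m\ge1$ are
$\lesssim\Lambda^{-4}\lambda^3k^3\lesssim\lambda^3k^{-1}$.
\item The terms $F_j^{0,m}[u_j]$ with $m\ge4$ are $\lesssim\lambda^3k^{3-m}$.
\item The last term is $\diver B_j^{0,3}[u_j]$. By translation invariance, $B_j^{0,3}$ maps
constants to constants. We may therefore subtract $B_j^{0,3}[u_j(z)]$, and \eqref{eq:osc}
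gives the bound $\lambda^3k^{-3/4}$.
\end{itemize}
This proves the bound on $g-\cN(u_j)$. It follows that $[g]^*_{j,z}\lesssim\lambda^3\log k$.
Since $w_j=G_jg+G_j\Theta$, we get $\|w_j\|_{j,z}\lesssim\lambda k^{-2}\log k$. Summing as in
\eqref{eq:osc}, we find that $|\nabla u_j|\lesssim\lambda^2$ and that the oscillation of
$\nabla u_j$ on $Q(z,C2^{-j})$ is $\lesssim\lambda^2k^{-3/4}$. The remaining claims follow.
\end{proof}

We now smooth the solution at the variable scale $\ell/\Lambda$. Extend $\ell$ by zero for
$t\le0$ and by $\ell(1,x)$ for $t>1$. Let $\zeta_j$ be the indicator of
$\{2^j\ell\le\Lambda\}$, mollified over parabolic balls of radius $\Lambda2^{-j}/10$. Put
$\omega_j=\zeta_j-\zeta_{j+1}$. On $\cD$,
\begin{equation}\label{eq:omega}
\sum_{j\ge0}\omega_j=1,\qquad
\operatorname{supp}\omega_j\subset\{0.45\Lambda\le2^j\ell\le1.1\Lambda\},\qquad
|\partial_t^a\nabla^b\omega_j|\lesssim\lambda^{2a+b}.
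\end{equation}
The partition varies on the scale $\ell$, which is much longer than the smoothing scale.

Let $v=u-Z$. It satisfies $\cL v+\nabla p=g^\sharp$, and $g^\sharp$ is continuous in $t$ and
smooth in $x$. Put $\psi_j=K_j\curl N_jg$, so that $v-J_jv=\curl\psi_j$ by
Lemma~\ref{lem:kernel}(i). Define
\[
U=v-\curl\sum_j\omega_j\psi_j .
\]
This field is solenoidal, $C^1$ in $t$ and smooth in $x$.

\begin{proposition}[Equation for the regular part]\label{prop:U}
We have $|U|\lesssim\lambda$ and $|\nabla U|\lesssim\lambda^2$. There is a periodic function
$\pi$ such that
\begin{equation}\label{eq:U}
\partial_tU-\Delta U-\cN(U)+\nabla\pi=f,\qquad
\int_\cD t^3|f|^2\lesssim\Lambda^{-2/3}\int_\cD t^3\lambda^6 .
\end{equation}
Moreover, if $C_0/4\le k=2^j\ell(z_0)\le\Lambda/4$, then
\begin{equation}\label{eq:close}
\|u_j-J_jU\|_{j,z_0}\lesssim k\,\Lambda^{-1/3}\lambda(z_0).
\end{equation}
\end{proposition}

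\begin{proof}
Put $p_j=(1-H_j)\diver N_jg$. From $\curl\curl=-\Delta+\nabla\diver$ we obtain
$\curl\cL\psi_j=(1-J_j)g+\nabla p_j$. Hence \eqref{eq:U} holds with
$\pi=p+\sum_j\omega_jp_j$ and
\[
f=\sum_i\omega_i\bigl(J_ig-\cN(U)\bigr)-U
+\sum_i\Bigl(p_i\nabla\omega_i-\nabla\omega_i\times\cL\psi_i-\curl[\cL,\omega_i]\psi_i\Bigr).
\]

Fix $z_0$ and use the notation of Lemma~\ref{lem:improve}. Choose $l$ with
$\Lambda/2<k_l\le\Lambda$. On $B(z_0,\ell/16)$ only the indices with $|i-l|\le1$ occur.
Because $\sum\omega_i=1$, we may replace $p_i$ and $\psi_i$ in the last sum by $p_i-p_l$ and
$\psi_i-\psi_l$. Now
\[
\psi_i-\psi_{i+1}=\curl T_ig,\qquad p_i-p_{i+1}=\diver\cL T_ig,\qquad
[g]^*_{i,z}\lesssim\lambda^3 .
\]
By Lemma~\ref{lem:calc}(iii),
$\|\nabla^b(\psi_i-\psi_l)\|_{l,z}\lesssim2^{(b-3)l}\lambda^3$ for $b\le2$. By
Lemma~\ref{lem:kernel}(iii), the quadratic means of $p_i-p_l$ and $\cL(\psi_i-\psi_l)$ on
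$Q(z,2^{-l})$ are $\lesssim2^{-l}\lambda^3$. Every term of the last sum in $f$ contains at
least one derivative of $\omega_i$. By \eqref{eq:omega}, this sum is therefore
$\lesssim\lambda2^{-l}\lambda^3\lesssim\Lambda^{-1}\lambda^3$ in quadratic mean.

Next, $U-J_lv=-\curl\sum_i\omega_i(\psi_i-\psi_l)$, and $J_lv=u_l-J_lZ$. With \eqref{eq:Z}
we get
\begin{equation}\label{eq:Uu}
\|U-J_lv\|_{l,z}+\|U-u_i\|_{l,z}\lesssim\Lambda^{-2}\lambda,\qquad|i-l|\le1 .
\end{equation}
This gives the bounds on $U$ and $\nabla U$, as well as
$|\cN(U)-\cN(u_i)|\lesssim\Lambda^{-1}\lambda^3$. Since $J_i1=1$,
Lemma~\ref{lem:improve}(ii) shows that
\[
J_ig-\cN(u_i)=J_i\bigl(g-\cN(u_i)\bigr)+(J_i-1)\cN(u_i)
\]
is $\lesssim\Lambda^{-1/3}\lambda^3$ in quadratic mean. Also
$|U|\lesssim\lambda\le\Lambda^{-16}\lambda^3$. Altogether,
\[
\fint_{B(z_0,\ell/16)}|f|^2\lesssim\Lambda^{-2/3}\lambda^6 .
\]
On this ball $t$ and $\lambda$ are comparable to their values at $z_0$. We multiply by
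$t_0^3$ and integrate over $z_0$, which proves the bound in \eqref{eq:U}.

Finally, write
\[
u_j-J_jU=J_jZ+J_j(J_lv-U)+\sum_{i\ge l}J_jG_ig .
\]
In the seminorm $\|\cdot\|_{j,z_0}$, the first term is $\lesssim\Lambda^{-4}\lambda k^\eta$
by \eqref{eq:Z}. The second is $\lesssim4^{s(l-j)}\Lambda^{-2}\lambda\le\Lambda^{-1}\lambda$
by \eqref{eq:Uu}. By Lemmas~\ref{lem:calc}(iv) and~\ref{lem:improve}(i), the third is
$\lesssim\sum_{i\ge l}(k/k_i)\lambda k_i^\eta\lesssim k\Lambda^{\eta-1}\lambda$. This proves
\eqref{eq:close}.
\end{proof}

The next lemma shows that $\ell$ can be small only where $U$ or the noise is large.

\begin{lemma}[Control of the regularity scale]\label{lem:contact}
For all sufficiently large $\Lambda$,
\[
\int_\cD t^3\lambda^6\lesssim\int_\cD t^3\bigl(|U|^6+|\partial_tU|^2\bigr)
+\int_\cD t^3\ell_2^{-6}.
\]
\end{lemma}

\begin{proof}
Call $z_0$ a \emph{contact point} if $h_1(z_0)\le2\ell(z_0)$. At such a point $4\ell$ is
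not admissible. So there is $j$ with $k=2^j\ell\ge C_0/4$ and
$\|u_j\|_{j,z_0}>\frac12\lambda k^\eta$. Since $2\eta-1<\eta$,
Lemma~\ref{lem:improve}(i) forces $k\le k_*$ for large $\Lambda$, where $k_*$ does not
depend on $\Lambda$. By \eqref{eq:close}, again for large $\Lambda$,
\[
\frac{\lambda^2}{16}\le\|J_jU\|_{j,z_0}^2
\lesssim\fint_{Q(z_0,C2^{-j})}\bigl(|U|^2+16^{-j}|\partial_tU|^2\bigr).
\]
As $1\le k\le k_*$, it follows that
\begin{equation}\label{eq:contact}
\lambda(z_0)\lesssim\int_{B(z_0,\ell(z_0)/2)}\bigl(|U|^6+|\partial_tU|^2\bigr).
\end{equation}

Let $z=(t,x)$ be a point with $\ell(z)=\ell_1(z)$. Choose $z'$ with
$h_1(z')+|z-z'|\le\ell(z)+\frac12\inf h_1$. Then
$\ell(z')\ge\ell(z)-|z-z'|\ge\frac12h_1(z')$, so $z'$ is a contact point. Moreover
$\ell(z)\ge\frac12\ell(z')+|z-z'|$. Since $\ell(z)\le\frac12\sqrt t$, we also have
$t\le\frac43t'$.

Apply the Vitali covering lemma to the balls $B(z',\ell(z')/2)$ centred at contact points.
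It gives disjoint balls of this family, with centres $z_n=(t_n,x_n)$, such that every ball
of the family meets one of them. If two such balls meet, their radii are comparable, and so
are the times of their centres. Consequently, wherever $\ell=\ell_1$,
\[
t^3\lambda(z)^6\lesssim\sum_nt_n^3\bigl(\ell(z_n)+|z-z_n|\bigr)^{-6}.
\]
The parabolic dimension is $5$, so the $n$th term has integral $\lesssim t_n^3\lambda(z_n)$.
We now sum \eqref{eq:contact} over the disjoint balls. At all other points
$\lambda=\ell_2^{-1}$.
\end{proof}

\section{Coercivity and global continuation}\label{sec:global}

We need one result from nonlinear Calder\'on--Zygmund theory. It is due to Iwaniec
\cite{Iw} and, for exponents below two, to DiBenedetto and Manfredi \cite{DM}; see
\cite{Mi} for the local form. Put $\mathsf a(y)=|y|^{-2/3}y$ for $y\in\R^3$. Suppose that
$\pi\in W^{1,4/3}(B_{2R})$, $\Psi\in L^2(B_{2R})$ and
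$\diver\mathsf a(\nabla\pi)=\diver\mathsf a(\Psi)$. Then, with a universal constant,
\begin{equation}\label{eq:CZ}
\fint_{B_R}|\nabla\pi|^2\lesssim\Bigl(\fint_{B_{2R}}|\nabla\pi|^{4/3}\Bigr)^{3/2}
+\fint_{B_{2R}}|\Psi|^2 .
\end{equation}
The following lemma is the only place where (T) is used.

\begin{lemma}[Deterministic coercivity]\label{lem:energy}
Let $U$ be periodic, solenoidal, $C^1$ in $t$ and smooth in $x$, with
$\partial_tU-\Delta U-\cN(U)+\nabla\pi=f$ and $\pi$ periodic. There are constants $c,C>0$,
depending only on $\beta>\frac14$, such that
$\mathcal H=C\|\nabla U\|_2^2+\frac\beta4\|U\|_4^4$ satisfies
\[
\frac{\dd\mathcal H}{\dd t}+c\bigl(\|\partial_tU\|_2^2+\|\Delta U\|_2^2+\|U\|_6^6\bigr)
\lesssim\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Let $X=\|\Delta U\|_2$ and $Y=\||U||\nabla U|\|_2$. Testing with $-\Delta U$ and with
$\partial_tU$ gives
\begin{gather*}
\tfrac12\tfrac{\dd}{\dd t}\|\nabla U\|_2^2+X^2+\beta Y^2-XY\le\|f\|_2X,\\
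\tfrac{\dd}{\dd t}\bigl(\tfrac12\|\nabla U\|_2^2+\tfrac\beta4\|U\|_4^4\bigr)
+\tfrac12\|\partial_tU\|_2^2\le\|f\|_2^2+Y^2 .
\end{gather*}
The quadratic form in the first line is positive definite because $\beta>\frac14$. A linear
combination of the two lines therefore controls $X^2+Y^2+\|\partial_tU\|_2^2$.

To control $\|U\|_6^6$, put $P=f-\partial_tU+\Delta U-U\cdot\nabla U$. The equation reads
$\beta|U|^2U=P-\nabla\pi$, that is, $\beta^{1/3}U=\mathsf a(P-\nabla\pi)$. Define $\Psi$ by
$\mathsf a(\Psi)=\mathsf a(\nabla\pi)-\mathsf a(\nabla\pi-P)$. Since $\diver U=0$, we have
$\diver\mathsf a(\nabla\pi)=\diver\mathsf a(\Psi)$. Since $\mathsf a$ is globally
$\frac13$-H\"older continuous, $|\Psi|\lesssim|P|$. Testing with $\pi$ gives
$\|\nabla\pi\|_{4/3}\le\|\Psi\|_{4/3}$. We let $R\to\infty$ in \eqref{eq:CZ}, so that the
means over balls become means over $\T$. This yields $\|\nabla\pi\|_2\lesssim\|P\|_2$,
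uniformly in $L$. Hence
$\|U\|_6^6\lesssim\|P\|_2^2\lesssim\|f\|_2^2+\|\partial_tU\|_2^2+X^2+Y^2$.
\end{proof}

For fixed $\eps>0$, the field $v=u-Z$ satisfies the equation of this lemma with
$|f|\le C_{\eps}(1+|v|^2+|\nabla v|)$, where $C_\eps$ is random. Gronwall's inequality bounds
$v$ in $H^1$ on bounded time intervals. This gives the global regularity of \eqref{eq:reg}
stated in Section~\ref{sec:setting}.

\begin{proposition}[A priori bound]\label{prop:apriori}
Fix $\Lambda$ sufficiently large. For all $\eps\in(0,1]$ and all smooth data,
\begin{equation}\label{eq:ext}
\int_\cD t^3\lambda^6\lesssim\int_\T\bar b(x)^{18}\dd x,
\end{equation}
with a constant that does not depend on $\eps$, $L$ or the datum. For fixed $L$,
\begin{equation}\label{eq:cdi}
\|u_\eps(t)\|_{-\eta}\lesssim t^{-3}\sup_{[0,1]\times\T}b_\eps^{18},\qquad0<t\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:energy} to \eqref{eq:U}, multiply by $t^3$ and integrate. For small $t$
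we have $\lambda\lesssim t^{-1/2}$, so $t^3\mathcal H(t)\to0$ as $t\downarrow0$. The weight
produces the term $3\int t^2\mathcal H$. Using
$\|\nabla U\|_2^2\le\int|U||\Delta U|$ and Young's inequality, we have for every $h>0$
\[
t^2\mathcal H\le h\,t^3\bigl(\|\Delta U\|_2^2+\|U\|_6^6\bigr)+C_hL^3 .
\]
Therefore
\[
\int_\cD t^3\bigl(|U|^6+|\partial_tU|^2\bigr)\lesssim L^3+\int_\cD t^3|f|^2
\lesssim L^3+\Lambda^{-2/3}\int_\cD t^3\lambda^6 .
\]
Lemma~\ref{lem:contact} and \eqref{eq:l2} now give
\[
\int_\cD t^3\lambda^6\le C\Lambda^{-2/3}\int_\cD t^3\lambda^6+C_\Lambda\int_\T\bar b^{18},
\]
where $C$ does not depend on $\Lambda$. The left side is finite, so choosing $\Lambda$ large
proves \eqref{eq:ext}.

Since $\ell$ is $1$-Lipschitz,
\begin{equation}\label{eq:point}
t_0^3\lambda(z_0)\lesssim\int_{B(z_0,\ell(z_0)/2)}t^3\lambda^6 .
\end{equation}
Hence $\lambda_*=\sup_x\lambda(t,x)$ is bounded by a constant times the right side of
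\eqref{eq:cdi}. Let $j_0$ be the first index with $2^{j_0}\ge C_2\lambda_*$. Then
\begin{equation}\label{eq:series}
u=u_{j_0}+\sum_{j\ge j_0}G_j(g+\Theta).
\end{equation}
By Lemma~\ref{lem:improve}(i), at time $t$ we have $|u_{j_0}|\lesssim\lambda_*$ and
$\bb{g+\Theta}_{j,z}\lesssim\lambda_*2^{\eta j}$. Lemma~\ref{lem:calc}(v) gives
\eqref{eq:cdi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}\textup{(i)--(iii)}]
Fix $T$ and $R\ge1$. Let $b$ bound $b_\eps$ and $b_{\eps'}$ on $[0,T+1]\times\T$, and let $D$
bound $D_{\eps,\eps'}$ there. Propositions~\ref{prop:local} and~\ref{prop:apriori} can be
applied from any starting time. Consider smooth data of norm at most $R$. We use
Proposition~\ref{prop:local}(i) on an initial interval, and afterwards \eqref{eq:cdi}
started at time $(t-1)_+$. This gives
\begin{equation}\label{eq:globalbound}
\sup_{t\le T}\|u_\eps(t)\|_{-\eta}\le C(R+b)^C .
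\end{equation}
Proposition~\ref{prop:local} therefore applies on every subinterval of length
$(R+b)^{-C}/C$. Iterating it on overlapping subintervals yields
\begin{equation}\label{eq:stab}
\|u_\eps-u'_{\eps'}\|_{\mathbb X_T}\le\exp\bigl(C_T(R+b)^C\bigr)
\bigl(\|u_0-u_0'\|_{-\eta}+D\bigr).
\end{equation}
By density, the solution maps extend to $E$ and keep these bounds.

By Proposition~\ref{prop:noise}, $\sum_iD_{2^{-i},2^{-i-1}}$ converges almost surely,
uniformly on bounded sets. So $u_{2^{-i}}$ converges almost surely in $\mathbb X_T$,
uniformly for bounded data. We call the limit $\Phi$. It is adapted and locally Lipschitz in
the datum, and \eqref{eq:stab} remains valid for $\eps'=0$. Hence $u_\eps\to\Phi$ in
probability, uniformly for bounded data and for every mollifier. By \eqref{eq:globalbound}
and the moment bounds on $b$, the convergence holds in every $L^p(\Omega)$. This proves (i).
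Passing to the limit in \eqref{eq:cdi}, started at time $(t-1)_+$, and using the stationarity
of the noise proves (iii).

We check that $\Phi$ is a solution. For each fixed $j$, the fields $u_j$, $e_j$ and
$\bF_j[u_j]^\sharp$ converge along the approximation. On compact subsets of $\{t>0\}$,
Lemma~\ref{lem:rem} applies with $d=\min\{\sqrt t,h\}$ for a small $h>0$, started at a
slightly earlier time. It gives $\|e_j\|_{j,z}\lesssim4^{-j}$ and
$[R_j]^*_{j,z}\lesssim2^{(\eta-1)j}$, uniformly along the approximation. The conditions of
Definition~\ref{def:sol} therefore pass to the limit.

Finally, let two solutions have the same datum. Proposition~\ref{prop:local}(ii), with $D=0$,
shows that they agree on an initial interval. Its length depends only on $b$ and on their
norms in $\mathbb X_T$. A time shift of a solution is a solution for the shifted noise, and
the shift does not increase the norm. Repeating the argument proves uniqueness on $[0,T]$.
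\end{proof}

\section{Invariant measures and the whole space}\label{sec:long}

\begin{proof}[Proof of Theorem~\ref{thm:torus}\textup{(iv)}]
The regularized flow at time $t+t'$ is the composition of the flow up to time $t$ with an
independent copy of the flow up to time $t'$. The convergence in (i) is uniform on bounded
sets, so $\Phi$ has the same property. Hence $\Phi$ is Markov, and it is Feller by (ii).

The constants $c_\eps$ do not depend on $\eta$. We may therefore apply \eqref{eq:cdi} with an
exponent $\eta'\in(\frac12,\eta)$ and pass to the limit by lower semicontinuity. This gives
$\sup_{t\ge1}\E\|\Phi_t(0)\|_{-\eta'}<\infty$. Bounded sets of solenoidal fields in
$\mathcal C^{-\eta'}$ are relatively compact in $E$. The Krylov--Bogoliubov theorem gives an
invariant measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:space}]
For a large integer $L$, solve \eqref{eq:reg} on the torus of side $L$ with $\eps=1/L$ and
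zero datum. Shift the solution and the noise in time by an independent variable that is
uniformly distributed on $[L,2L]$. Call the result $(u^L,\xi^L)$. Its law is invariant under
spatial translations. A further time shift by $h$ changes its law by $O(|h|/L)$ in total
variation.

Apply \eqref{eq:ext} on any unit time interval after the initial time. By
Proposition~\ref{prop:noise}, the expectation of its right side is $O(L^3)$. The law of
$\lambda$ is invariant under spatial translations. Hence \eqref{eq:point} shows that the
supremum of $\lambda$ over a unit cube, during the second half of the interval, has
expectation bounded uniformly in $L$.

Combine this with \eqref{eq:start}. For each compact set we obtain a tight family of random
variables $a_L$ such that, on that set and for $2^j\ge a_L$,
\begin{equation}\label{eq:tight}
\|u_j^L\|_{j,z}+\bb{g+\Theta}_{j,z}\le a_L2^{\eta j},\qquad
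\|e_j\|_{j,z}\le a_L4^{-j},\qquad[R_j]^*_{j,z}\le a_L2^{(\eta-1)j}.
\end{equation}
The same bounds hold with a slightly smaller $\eta$ and slightly larger $s$ and $r$. By
\eqref{eq:series}, localized with a cutoff, the laws of $u^L$ are then tight in
$C(\R;\mathcal C^{-\eta}_{\rm loc})$. For each large $j$, the fields $u_j^L$ are also
precompact in the seminorms $\|\cdot\|_{j,z}$ on the event that $a_L$ is bounded.

On a fixed compact set and for large $L$, the noise $\xi^L$ has the law of white noise on
$\R\times\R^3$. By the finite range, the coefficients of $\bF_j$ are the same functions of the
noise as on $\R^3$. As $\eps\to0$ these functions converge in probability to the coefficients
for $\eps=0$. Along a subsequence, the solutions, the noises, the coefficients and the
variables $a_L$ therefore converge jointly in law. In the limit, the coefficients are those
that belong to the limiting noise $\xi$ with $\eps=0$.

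By Skorokhod's theorem we may assume almost sure convergence. For each large $j$, the fields
$e_j$ and $\bF_j[u_j]^\sharp$ then converge, and \eqref{eq:tight} passes to the limit. We have
$\curl(\cL u^L-\bF_j[u^L_j]^\sharp)=\curl R_j^\sharp$, and $R_j$ tends to zero as $j\to\infty$,
uniformly along the subsequence. So the limit $u$ satisfies Definition~\ref{def:sol} on
$\R\times\R^3$. Invariance under translations, and independence of the future noise from the
past, are preserved under convergence in law.
\end{proof}

\begin{remark}[Small noise]
The renormalization does not remove the nonlinear terms. The objects in \eqref{eq:list} are
polynomials in $\sigma$, so their distance from the objects with $\sigma=0$ is $O(|\sigma|)$.
The proof of \eqref{eq:stab} applies to this comparison. Since $c_\eps=0$ for $\sigma=0$, the
flow $\Phi$ converges as $\sigma\to0$ to the flow of the deterministic tamed equation with the
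original parameters $\nu$, $\beta$ and $\alpha$.
\end{remark}

\end{document}
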